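\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\H{{\mathbb H}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\a{{\mathbf a}}
\def\b{{\mathbf b}}
\def\o{{\mathbf o}}

\begin{document}
\title[The sharp constant in the endpoint restriction estimate]{The sharp constant in the endpoint restriction estimate for the paraboloid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be the extension operator for the paraboloid in $\R^4$ over $[-1,1]^3$. We prove that the supremum of $\int_{B_R}|Ef|^{8/3}$ over all $|f|\le 1$ equals $8\log R+O(1)$, so the constant function is extremal up to a bounded error. The corresponding formula holds in every dimension. The only substantial external input is Alesker's theorem on the quaternionic Monge--Amp\`ere equation on a flat torus.
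\end{abstract}
\maketitle

\section{Restriction estimates at the critical exponent}

Write $e(z)=e^{2\pi iz}$ and $d=n-1\ge 1$. The extension operator for the paraboloid in $\R^n$ is
$$Ef(x',x_n)=\int f(\xi)\,e(x'\cdot\xi+x_n|\xi|^2)\,d\xi,\qquad (x',x_n)\in\R^d\times\R .$$
Stein's problem for this surface is usually stated as follows.

\begin{conjecture}[Restriction conjecture]
If $p>\frac{2n}{n-1}$ and $f$ is supported in $[-1,1]^d$, then $\|Ef\|_{L^p(\R^n)}\lesssim\|f\|_p$.
\end{conjecture}

In $\R^4$ the critical exponent is $\frac83$. Guth \cite{G} reached $p>\frac{14}5$. Demeter \cite{D} showed that any improvement of Wolff's Kakeya maximal estimate in $\R^4$ gives
\begin{equation}\label{local}
\|Ef\|_{L^p(B_R)}\lesssim_\epsilon R^\epsilon\|f\|_\infty
\end{equation}
for some $p<\frac{14}5$. Later, the method of Wang and Wu \cite{WW} led to $p>2+\frac{200}{251}$ in \cite{BCC} and to a further gain in \cite{M}.

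In October 2026, OpenAI \cite{OA} released a proof of the local smoothing conjecture in all dimensions. It yields the Restriction conjecture, as well as \eqref{local} at $p=\frac{2n}{n-1}$. Building on it, Chung \cite{C} obtained the estimates on the Knapp line for the sphere. Temur \cite{T} proved the critical square function estimate for the paraboloid with a polylogarithmic loss.

At the critical exponent some loss in \eqref{local} is unavoidable. We determine it up to a bounded additive error. From now on
$$p=\frac{2n}{n-1}=2+\frac2d .$$
We fix a set $\Omega\subset[-1,1]^d$ of positive measure such that the $r$-neighborhood of $\partial\Omega$ has volume $O(r)$ for $0<r\le2$. Cubes and balls are examples.

\begin{theorem}\label{main}
For each $n\ge2$ and each ball $B_R\subset\R^n$ of radius $R\ge 2$,
$$\sup_{|f|\le 1_\Omega}\int_{B_R}|Ef|^{\frac{2n}{n-1}}=|\Omega|\log R+O(1),$$
where the error depends only on $n$ and $\Omega$. If $B_R$ is centered at the origin, the integral for $f=1_\Omega$ satisfies the same formula. In particular, for $n=4$ and $f:[-1,1]^3\to\C$,
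$$\int_{B_R}|Ef|^{8/3}\le(8\log R+C)\,\|f\|_\infty^{8/3},$$
and the number $8$ cannot be lowered.
\end{theorem}

Thus, for balls centered at the origin, $|f|\le1_\Omega$ implies
$$\int_{B_R}|Ef|^p\le\int_{B_R}|E1_\Omega|^p+C .$$
For $n\ge3$ the exponent is not an even integer, so this majorant inequality cannot be seen by expanding the power.

It is natural to ask whether $\int_{B_R}|Ef|^p\le(1+o(1))\log R\,\|f\|_p^p$ uniformly in $f$. We do not prove this. Our argument uses the regularity of the majorant $1_\Omega$.

\medskip

The proof extends the time axis to a three dimensional parameter space. To each parameter we attach a density on $\R^{3d}$ and its quaternionic Monge--Amp\`ere energy. Up to a negligible error this energy is superharmonic (Section \ref{s3}), and its mass on the time axis dominates $\int|Ef|^p$. Evaluating it at one distant point gives a weighted estimate with the exact constant (Section \ref{s4}). In Section \ref{s5} we complete a near extremizer to a vector valued function of modulus $1$ on $\Omega$. The contribution of large times is then known precisely and can be subtracted.

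The idea of computing the Laplacian of the energy of a fully nonlinear equation in an auxiliary parameter, and of doing so over the quaternions, is due to \cite{OA}. It is related to Serre's compensated integrability \cite{S}. We know \cite{OA} only through the accounts in \cite{C} and \cite{R}, and we make no claim of priority for the mechanism in Sections \ref{s2} and \ref{s3}. No result of \cite{OA} is used below.

\section{The quaternionic Monge--Amp\`ere operator}\label{s2}

Let
$$\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\quad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad e_\alpha=-i\sigma_\alpha .$$
We identify $\H$ with the real span of $I,e_1,e_2,e_3$. Quaternionic conjugation is then the adjoint $*$, and a self-adjoint quaternion is a real scalar.

A point of $\R^{3d}$ is written $x=(x_1,x_2,x_3)$ with $x_\alpha\in\R^d$. We identify it with the column in $\H^d$ whose entries are $\sum_\alpha e_\alpha x_{\alpha j}$. Put
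$$D_j=\sum_{\alpha=1}^3e_\alpha\frac{\partial}{\partial x_{\alpha j}},\qquad DU=(D_jU)_{j\le d},\qquad H(U)=(-D_jD_lU)_{j,l\le d}.$$
For real $U$ the matrix $H(U)$ is self-adjoint, with trace $\Delta U$. If the real Hessian of $U$ at a point is $\xi\otimes\xi$, then $H(U)=\xi\xi^*$ there. This is the usual quaternionic Hessian, for functions on $\H^d$ that do not depend on the real parts.

A self-adjoint quaternionic $d\times d$ matrix $A$ has $d$ real eigenvalues, each occurring twice when $A$ acts on $(\C^2)^d$. Their product is the Moore determinant $M(A)$. The following facts come from the corresponding ones for complex matrices. If $A,B\ge0$, then $M(A+B)\ge M(A)+M(B)$. The derivative of $M$ at $A>0$ in the direction $B$ is $M(A)\operatorname{Re}\operatorname{tr}(A^{-1}B)$.

Let $\T=(\R/\ell\Z)^{3d}$ and $c>0$. A smooth real function $U$ on $\T$ is {\em admissible} if $A_U:=cI+H(U)>0$. For such $U$, write
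$$\mathcal C=M(A_U)A_U^{-1},\qquad L_U\psi=\operatorname{Re}\operatorname{tr}(\mathcal CH(\psi)).$$
Then $L_U$ is elliptic, and it is the linearization of $U\mapsto M(A_U)$.

\begin{lemma}\label{div}
If $\phi$ is Lipschitz and $\psi$ is smooth, both real valued, then
$$\int_\T(D\phi)^*\,\mathcal C\,D\psi=-\int_\T\phi\,L_U\psi .$$
In particular, the left side is real.
\end{lemma}
\begin{proof}
We claim that $\sum_{j,\alpha}(\partial_{\alpha j}\mathcal C_{lj})e_\alpha=0$ for each $l$. At a given point this expression is linear in the symmetric tensor $\nabla^3U$. It is therefore enough to test it on $\xi\otimes\xi\otimes\xi$. With $A=A_U$, it then becomes the $l$th entry of
$$M(A)\big[(\xi^*A^{-1}\xi)A^{-1}-A^{-1}\xi\xi^*A^{-1}\big]\xi .$$
This vanishes because $\xi^*A^{-1}\xi$ is real.

Take adjoints in the claim and integrate by parts. The left side of the lemma becomes $-\int\phi\sum e_\alpha^*\mathcal C_{jl}e_\beta\,\partial_{\alpha j}\partial_{\beta l}\psi$. The sum equals $L_U\psi$, as is seen by testing on $\xi\otimes\xi$.
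\end{proof}

So $L_U$ is symmetric and nonpositive. Integrating along line segments in the convex set of admissible functions gives three consequences. First, $\int_\T M(A_U)=c^d\ell^{3d}$. Second, the functional
$$\F(U)=\int_0^1\int_\T U\,M(cI+\lambda H(U))\,dx\,d\lambda$$
has derivative $\phi\mapsto\int_\T\phi\,M(A_U)$, and it is concave. Third, taking $\psi=W-U$ and $\phi=\psi_+$ shows that for admissible $U,W$,
\begin{equation}\label{comp}
\int_\T(W-U)_+\,M(A_W)\le\int_\T(W-U)_+\,M(A_U).
\end{equation}

\begin{theorem}[Alesker \cite{A}]\label{alesker}
Let $\varrho>0$ be smooth on $\T$, with $\int_\T\varrho=c^d\ell^{3d}$. There is an admissible $U$, unique up to a constant, such that $M(A_U)=\varrho$.
\end{theorem}

The theorem in \cite{A} concerns compact manifolds with a flat hyperK\"ahler metric. We apply it on $\H^d/\ell\Z^{4d}$ to data independent of the real parts. By uniqueness, the solution is independent of them too.

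\medskip

We also need explicit comparison functions. Call a smooth $W\le0$ on $\R^{3d}$ a {\em barrier} if $H(W)\ge0$ and $|\nabla^jW(x)|\lesssim|x|^{-1-j}$ for $j\le2$ and large $|x|$. An example is $W_0=-(1+|x|^2)^{-1/2}$, for which
\begin{equation}\label{W0}
H(W_0)\ge3(1+|x|^2)^{-\frac52}I,\qquad M(H(W_0))=3^d(1+|x|^2)^{-\frac{3d+2}2}.
\end{equation}
Let $y\in\R^{2d}$ consist of any two of the blocks $x_1,x_2,x_3$. For $0\le\tau\le1$ and $0<\delta\le1$, set
$$\kappa(y)=\pi^{-d}e^{-|y|^2}+\tau(1+|y|^2)^{-d-1},\qquad\kappa_\delta(y)=\delta^{-2d}\kappa(y/\delta),$$
$$\omega=\frac{(2\pi)^d}{d!},\qquad\nu=\Big(\frac1\omega\int\kappa\Big)^{1/d},\qquad r=(|y|^2+\delta^2)^{1/2}.$$

\begin{lemma}\label{barrier}
Let $0\le G\in C_c^\infty(\R^{3d})$. There is a barrier $W$, equal to $KW_0$ outside a ball $\K\supset\operatorname{supp}G$, such that
\begin{enumerate}
\item[(a)] $W=\nu G\log r+O(1)$;
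\item[(b)] $M(H(W))\ge G^d\kappa_\delta+M(H(W_0))$;
\item[(c)] $M(I+\lambda H(W))\le\lambda^dG^d\kappa_\delta+O(r^{\frac12-2d})$ on $\K$, for $0\le\lambda\le1$.
\end{enumerate}
Here $K$, $\K$ and the implicit constants depend only on $d$, on a bound for $\|G\|_{C^2}$, and on a ball containing $\operatorname{supp}G$.
\end{lemma}
\begin{proof}
For a function $\Theta(z)$ of $z=|y|^2$ we have $H(\Theta)=4\Theta'I+4\Theta''yy^*$. Its eigenvalues are $4\Theta'$, with multiplicity $d-1$, and $4(z\Theta')'$. Hence
$$\int_{|y|^2<z}M(H(\Theta))\,dy=\omega\,(2z\Theta'(z))^d .$$
Define $\Theta$ by $\Theta(0)=0$ and $2z\Theta'(z)=(\omega^{-1}\int_{|y|^2<z}\kappa)^{1/d}$. The last expression is comparable to $z$ for $z\le1$, and equals $\nu+O(1/z)$ for $z\ge1$. Thus $\Theta_\delta(y)=\Theta(|y|^2/\delta^2)+\nu\log\delta$ is smooth, and
$$M(H(\Theta_\delta))=\kappa_\delta,\qquad \Theta_\delta=\nu\log r+O(1),$$
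$$|\nabla\Theta_\delta|\lesssim r^{-1},\qquad0\le H(\Theta_\delta)\lesssim r^{-2}I .$$
The same eigenvalue formula gives $\frac14r^{-3/2}I\le H(r^{1/2})\le r^{-3/2}I$.

Choose a smooth $G_1\ge0$, supported in a ball $\K$ and equal to $1$ on $\operatorname{supp}G$. Put
$$W=G\Theta_\delta+G_1^2r^{1/2}+KW_0 .$$
On $\K$, the product rule gives
$$H(G\Theta_\delta+G_1^2r^{1/2})=GH(\Theta_\delta)+G_1^2H(r^{1/2})+O(G_1^2r^{-1}+G_1r^{-1/2}+1).$$
The error has norm at most $\frac14G_1^2r^{-3/2}+C$. By \eqref{W0}, for large $K$ we get $W\le0$ and $H(W)\ge GH(\Theta_\delta)+H(W_0)$. This proves (b), and (a) is clear. Finally, $I+\lambda H(W)\le\lambda GH(\Theta_\delta)+Cr^{-3/2}I$ on $\K$. Expanding the product of the eigenvalues gives (c).
\end{proof}

From now on $\ell$ is large and
$$c=\ell^{-3}\log\ell .$$
Given a barrier $W$, multiply it by $\chi(x/\ell)$, where $\chi$ is a fixed smooth cutoff equal to $1$ for $|x|\le\frac18$ and supported in $|x|\le\frac14$. Let $W^\ell$ be the periodic extension of the product. On the fundamental cube centered at $0$,
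\begin{equation}\label{cut}
A_{W^\ell}\ge\chi(x/\ell)H(W)+\tfrac c2I
\end{equation}
for large $\ell$, since derivatives falling on $\chi$ contribute $O(\ell^{-3})$. In particular, $W^\ell$ is admissible.

\section{A superharmonic energy}\label{s3}

In this section and the next, $f\in C_c^\infty(\R^d;\C^J)$. We write formulas as if $J=1$. In general, each sesquilinear expression is summed over the components. Put
$$u(t,x)=(2\pi)^{-d/2}\int f(\xi)e^{i(x\cdot\xi-t|\xi|^2/2)}d\xi,$$
$$N(t)=\int|u(t,x)|^p\,dx,\qquad m=\|f\|_2^2 .$$

Let $q=(q_1,q_2,q_3)=(t,w)\in\R\times\R^2$, with $s:=|w|>0$. Write $y=(x_2,x_3)$ and $w\xi=(q_2\xi,q_3\xi)$. For a polynomial $\beta(\xi,y)$ define
$$\Psi_q[\beta](x)=(2\pi^2s)^{-d/2}\int\beta(\xi,y)f(\xi)\,e^{i(x_1\cdot\xi-t|\xi|^2/2)}e^{-|y-w\xi|^2/2s}\,d\xi .$$
This is a Schwartz function of $x\in\R^{3d}$. The density we attach to $q$ is
$$\rho_q=|\Psi_q[1]|^2 .$$

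Let $k=(k_1,k_2,k_3)\in\R^{3d}$. Integrating first in $x_1$ and then in $y$ gives
\begin{multline}\label{fourier}
\int e^{ik\cdot x}\,\overline{\Psi_q[\beta']}\,\Psi_q[\beta]\,dx\\
=\int f(v-\tfrac{k_1}2)\overline{f(v+\tfrac{k_1}2)}\;e^{\Gamma}\;{\mathbb E}\big[\bar\beta'(v+\tfrac{k_1}2,Y)\,\beta(v-\tfrac{k_1}2,Y)\big]\,dv .
\end{multline}
Here $\bar\beta'$ is $\beta'$ with conjugated coefficients,
$$\Gamma=i\sum_\alpha q_\alpha\,k_\alpha\cdot v-\frac s4|k|^2,\qquad Y=wv+\frac{is}2(k_2,k_3)+(n_2,n_3),$$
and the $n_{\alpha j}$ are independent centered Gaussians of variance $s/2$. In particular $\int\rho_q=m$. Also, $\rho_q$ tends weakly to $|u(t,x_1)|^2dx_1\otimes\delta_0(y)$ as $s\to0$, locally uniformly in $t$.

The next lemma expresses the derivatives of $\rho_q$ in $q$ through a Gram matrix. At $q=(t,s,0)$, define the $\C^2$-valued functions
$$\a=\Psi_q[\o],\qquad\b_j=\Psi_q[\beta_j],$$
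where
$$\o=\begin{pmatrix}1\\0\end{pmatrix},\qquad\beta_j=\frac1{2s}\begin{pmatrix}s\xi_j+x_{2j}\\-ix_{3j}\end{pmatrix}.$$
Let $\b=(\b_j)_{j\le d}$. Note that $|\a|^2=\rho_q$.

\begin{lemma}\label{gram}
Let $\phi$ be real and smooth on $\R^{3d}$, and bounded together with its derivatives. At $q=(t,s,0)$,
\begin{align}
\int\phi\,\Delta_q\rho_q&=\int\b^*H(\phi)\b,\label{g1}\\
\int\phi\,\partial_{q_\alpha}\rho_q&=-\operatorname{Re}\int\sum_j\a^*e_\alpha(D_j\phi)\b_j,\label{g2}\\
\int|\b|^2&=\int|\xi|^2|f|^2+\frac{dm}{4s}.\label{g3}
\end{align}
\end{lemma}
\begin{proof}
We compute with $\phi=e^{ik\cdot x}$. Let $S_j=\sum_\alpha k_{\alpha j}\sigma_\alpha$. Then $D_j\phi=S_j\phi$, $H(\phi)_{jl}=-S_jS_l\phi$, and $\sum_jS_j^2=|k|^2I$. Put
$$\gamma_\alpha=\partial_{q_\alpha}\Gamma=ik_\alpha\cdot v-\tfrac14\delta_{\alpha2}|k|^2,\qquad\Sigma=\sum_\alpha\gamma_\alpha\sigma_\alpha .$$
Direct substitution shows that
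\begin{align*}
\beta_j(v-\tfrac{k_1}2,Y)&=(v_j+\tfrac i4S_j\sigma_2)\o+\tfrac1{2s}(n_{2j},-in_{3j})^T,\\
\bar\beta_j(v+\tfrac{k_1}2,Y)^T&=\o^T(v_j+\tfrac i4\sigma_2S_j)+\tfrac1{2s}(n_{2j},in_{3j}).
\end{align*}
Moreover,
$$\sum_jS_j(v_j+\tfrac i4S_j\sigma_2)=\sum_j(v_j+\tfrac i4\sigma_2S_j)S_j=-i\Sigma .$$
The random column with index $l$, times the random row with index $j$, has expectation $\delta_{jl}I/8s$. So for $\int\b^*H(\phi)\b$, the expectation in \eqref{fourier} equals
$$\o^T\Sigma^2\o-\frac1{8s}\sum_j\operatorname{tr}S_j^2=\sum_\alpha\gamma_\alpha^2-\frac{|k|^2}{4s}=e^{-\Gamma}\Delta_qe^\Gamma .$$
The last step uses $\Delta_qs=1/s$. This gives \eqref{g1} for exponentials, and hence for all $\phi$, since the densities involved are Schwartz functions.

For $\int\sum_j\a^*e_\alpha(D_j\phi)\b_j$, the expectation equals
$$-\o^T\sigma_\alpha\Sigma\,\o=-\gamma_\alpha-i\sum_\mu\epsilon_{\alpha\mu3}\gamma_\mu ,$$
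where $\epsilon$ is the alternating symbol. This integral is therefore
$$-\int\phi\,\Big(\partial_{q_\alpha}\rho_q+i\sum_\mu\epsilon_{\alpha\mu3}\partial_{q_\mu}\rho_q\Big)$$
for all $\phi$. For real $\phi$, its real part gives \eqref{g2}. Finally, \eqref{g3} is \eqref{fourier} with $k=0$.
\end{proof}

Let $\rho_q^\ell$ be the periodization of $\rho_q$. Put $\theta=c^d-m\ell^{-3d}$, which is positive for large $\ell$. By Theorem \ref{alesker} there is an admissible $U_q$ with
$$M(A_{U_q})=\rho_q^\ell+\theta .$$
If we normalize $U_q$ to have mean zero, it is smooth in $q$ for $s>0$, by the implicit function theorem in H\"older spaces. Define the energy
\begin{equation}\label{energy}
\E(q)=\max_{U\text{ admissible}}\Big[\F(U)-\int_\T U(\rho_q^\ell+\theta)\Big].
\end{equation}
By concavity, the maximum is attained at $U_q$. The bracket does not change when a constant is added to $U$. Taking $U=0$ shows that $\E\ge0$.

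\begin{proposition}\label{super}
Let $h(q)=\frac16|q|^2\int|\xi|^2|f|^2+\frac{dm}4s$. Then $\E-ch$ is superharmonic in the region $s>0$.
\end{proposition}
\begin{proof}
Rotate $(q_2,q_3)$ and $(x_2,x_3)$ by the same angle. This preserves $\rho$, and it conjugates $D$ and $H$ by a unit quaternion. It also rotates the lattice, which does not affect the computation below. We may thus work at $q=(t,s,0)$.

Write $U=U_q$, $A=A_U$ and $\phi_\alpha=\partial_{q_\alpha}U_q$, so that $L_U\phi_\alpha=\partial_{q_\alpha}\rho^\ell_q$. Since $U$ is a critical point in \eqref{energy}, we have $\partial_{q_\alpha}\E=-\int_\T U\partial_{q_\alpha}\rho_q^\ell$. Therefore
\begin{equation}\label{lap}
\Delta\E=P-\int_{\R^{3d}}U\Delta_q\rho_q,\qquad P:=-\sum_\alpha\int_\T\phi_\alpha L_U\phi_\alpha\ge0 .
\end{equation}

We evaluate $P$ in two ways, using the column $Z=\sum_\alpha(D\phi_\alpha)e_\alpha\in\H^d$. By Lemma \ref{div},
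$$\int_\T Z^*\mathcal CZ=-\sum_{\alpha,\mu}e_\alpha^*e_\mu\int_\T\phi_\alpha L_U\phi_\mu=P .$$
The terms with $\alpha\ne\mu$ cancel because $L_U$ is symmetric. On the other hand, $Z_j^*=\sum_\alpha e_\alpha D_j\phi_\alpha$, so \eqref{g2} gives
$$P=\operatorname{Re}\int_{\R^{3d}}(Z\a)^*\b .$$
The quaternion $Z^*A^{-1}Z$ is a nonnegative real number, and $\rho_q^\ell\le M(A)$. Hence
$$\int_{\R^{3d}}(Z\a)^*A^{-1}(Z\a)=\int_\T\rho_q^\ell\,Z^*A^{-1}Z\le P .$$
By Cauchy--Schwarz, $P\le P^{1/2}(\int\b^*A\b)^{1/2}$. Together with \eqref{g1} this gives
$$P\le\int\b^*A\b=\int U\Delta_q\rho_q+c\int|\b|^2 .$$
Now \eqref{lap} and \eqref{g3} show that $\Delta\E\le c\Delta h$.
\end{proof}

\section{A weighted space-time estimate}\label{s4}

We bound $\E$ from below near the time axis, and from above at one point. The minimum principle connects the two bounds.

\begin{proposition}\label{general}
Let $q^0=(0,s_0,0)$ with $s_0>0$, and let $W$ be a barrier such that $M(H(W))\ge\rho_{q^0}$. Then
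$$\int_\R\frac{N(t)\,dt}{(t^2+s_0^2)^{1/2}}\le4\omega^{1/d}\int|W|\,\rho_{q^0}.$$
\end{proposition}
\begin{proof}
{\em Step 1: the energy near the axis.} Fix $0\le g\in C_c^\infty(\R\times\R^d)$ and put
$$\mu(t)=\int\Big(g(t,x)|u(t,x)|^2-\frac{g(t,x)^{d+1}}{d+1}\Big)dx .$$
Apply Lemma \ref{barrier} with $y=(x_2,x_3)$, $\tau=0$, $\delta=s^{1/2}$ and $G=g(t,x_1)\chi(y)$. Here $0\le\chi\le1$ is a cutoff equal to $1$ near $0$. Then $\nu=\omega^{-1/d}$. Call the resulting barrier $V$. Its constants do not depend on $q$, so $V^\ell$ is admissible for all large $\ell$, uniformly in $q$. Fix such an $\ell$ and let $s\to0$.

By (a), (c) and $r\ge\delta$,
$$-\F(V^\ell)\le\frac{\nu}{d+1}\log\frac1\delta\int g(t,x)^{d+1}dx+O(1).$$
Here we used that $|y|^{\frac12-2d}(1+|\log|y||)$ is locally integrable on $\R^{2d}$.

The $y$-marginal of $\rho_q$ is $\int|f(\xi)|^2(\pi s)^{-d}e^{-|y-w\xi|^2/s}d\xi$. It follows that $\int\log(r/\delta)\,\rho_q=O(1)$. Using $V^\ell\le0$, (a), and the weak convergence of $\rho_q$, we obtain
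$$-\int_\T V^\ell(\rho_q^\ell+\theta)\ge\nu\log\frac1\delta\Big(\int g|u|^2dx-o(1)\Big).$$
Test \eqref{energy} with $V^\ell$, and recall that $\E\ge0$. Locally uniformly in $t$, we get
\begin{equation}\label{axis}
\E(q)\ge\frac{\mu_+(t)-o(1)}{2\omega^{1/d}}\,\log\frac1s\qquad(s\to0).
\end{equation}

{\em Step 2: the minimum principle.} The potential
$$\Pi(q)=\frac1{4\omega^{1/d}}\int\frac{\mu_+(t')\,dt'}{((t-t')^2+s^2)^{1/2}}$$
is harmonic for $s>0$. Since $\mu_+$ is continuous and compactly supported, $\Pi=\frac12\omega^{-1/d}(\mu_+(t)+o(1))\log\frac1s$ as $s\to0$, uniformly in $t$.

Fix a large radius $T$ and $\eta>0$. By Proposition \ref{super}, the function $\E-ch-\Pi+\eta\log(T/s)$ is superharmonic in $\{|q|<T,\ s>0\}$. By \eqref{axis}, it tends to $+\infty$ as $s\to0$. On $|q|=T$ it is at least $-c\max_{|q|=T}h-O(1/T)$, so the same bound holds at $q^0$. Let $\eta\to0$, then $\ell\to\infty$, then $T\to\infty$. This gives
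\begin{equation}\label{lower}
\liminf_{\ell\to\infty}\E(q^0)\ge\Pi(q^0).
\end{equation}

{\em Step 3: the energy at $q^0$.} Write $\rho=\rho_{q^0}$, and normalize $U=U_{q^0}$ by $\max U=0$. Since $\Delta U\ge-dc$, Green's formula on $\T$ shows that the mean of $|U|$ is $O(c\ell^2)$. Thus
\begin{equation}\label{small}
\theta\int_\T|U|\lesssim c^{d+1}\ell^{3d+2}=\frac{(\log\ell)^{d+1}}\ell\to0 .
\end{equation}
Also $U\le0$ and $M(cI+\lambda H(U))\ge\lambda^dM(A_U)$. So $\F(U)\le\frac1{d+1}\int_\T UM(A_U)$, and
$$\E(q^0)\le\frac d{d+1}\int_\T|U|\rho^\ell+o(1).$$

Fix $\eta>0$ and let $\widetilde W=((1+\eta)W)^\ell$. On the fundamental cube, $\rho^\ell$ differs from $\rho1_{|x|\le\ell/8}$ by less than any negative power of $\ell$. Hence \eqref{cut} gives $M(A_{\widetilde W})\ge(1+\eta)\rho^\ell$ for large $\ell$. By \eqref{comp}, $\widetilde W\le0$ and \eqref{small},
$$\eta\int_\T(\widetilde W-U)_+\,\rho^\ell\le\theta\int_\T(\widetilde W-U)_+\le\theta\int_\T|U|\to0 .$$
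We have $|U|\le|\widetilde W|+(\widetilde W-U)_+$. Letting $\ell\to\infty$ and then $\eta\to0$ yields
\begin{equation}\label{upper}
\limsup_{\ell\to\infty}\E(q^0)\le\frac d{d+1}\int|W|\rho .
\end{equation}

Combine \eqref{lower} and \eqref{upper}, and let $g$ approximate $|u|^{2/d}$. The integral of $\mu(t)(t^2+s_0^2)^{-1/2}$ then approaches that of $\frac d{d+1}N(t)(t^2+s_0^2)^{-1/2}$. The proposition follows.
\end{proof}

For very large $s_0$, the density $\rho_{q^0}$ is close to a Gaussian in $(x_1,x_3)$. This makes the right side computable.

\begin{proposition}\label{weighted}
Assume that $f$ is supported in $[-2,2]^d$, that $|f|\le1$, and that all derivatives of $f$ of order at most $3d+2$ are bounded by $B$. If $s\ge B^4$ and $s$ is large in terms of $d$, then
$$\int_\R\frac{N(t)\,dt}{(1+t^2/s^2)^{1/2}}\le2m\log s+C,$$
where $C$ depends only on $d$ and $J$.
\end{proposition}
\begin{proof}
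Let $q^0=(0,s,0)$, $\delta=s^{-1/2}$ and $\tilde\rho(x)=s^{3d}\rho_{q^0}(sx)$. The substitution $\xi=x_2+\delta z$ gives
$$\tilde\rho(x)=(\pi\delta^2)^{-d}e^{-|x_3|^2/\delta^2}|Q(x)|^2,$$
$$Q(x)=(2\pi)^{-d/2}\int f(x_2+\delta z)\,e^{ix_1\cdot z/\delta}e^{-|z|^2/2}dz .$$
Since $\delta B\le\delta^{1/2}$, integration by parts shows that
$$Q(x)=f(x_2)e^{-|x_1|^2/2\delta^2}+O\big(\delta^{1/2}(1+|x_1|/\delta)^{-3d-2}\big).$$
If $x_2\notin[-3,3]^d$, the main term vanishes and the integrand is supported where $|z|\gtrsim|x_2|/\delta$. The error then gains a factor $e^{-c_0|x_2|^2/\delta^2}$, with $c_0>0$.

This time take $y=(x_1,x_3)$ and $\tau=C\delta^{1/2}$. On the set where $x_2\in[-3,3]^d$ and $|y|\le1$, we have $\tilde\rho\le\kappa_\delta(y)$. Off this set, $\tilde\rho\le M(H(W_0))$ for small $\delta$, by \eqref{W0}.

Apply Lemma \ref{barrier} with a fixed cutoff $0\le G\le1$ that equals $1$ on this set. We get a barrier $W$ with
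$$M(H(W))\ge\tilde\rho,\qquad|W|\le\nu\log\frac1\delta+O(1)=\frac{\log s}{2\omega^{1/d}}+O(1),$$
since $\nu=\omega^{-1/d}+O(\delta^{1/2})$. The barrier $s^{-1}W(x/s)$ satisfies the hypothesis of Proposition \ref{general}. Multiply the conclusion of that proposition by $s$, and use $\int\rho_{q^0}=m\le4^d$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{s5}

The change of variables $x=2\pi x'$, $t=-4\pi x_n$ gives
\begin{equation}\label{change}
|Ef|^p\,dx'dx_n=\tfrac12|u|^p\,dx\,dt .
\end{equation}
Modulating $f$ translates $Ef$, so we may assume that $B_R$ is centered at the origin. We may also assume that $R$ is large. Constants may now depend on $\Omega$.

We start with a lower bound for large times. It does not require $f$ to be smooth.

\begin{lemma}\label{far}
Let $f:\R^d\to\C^J$ be supported within distance $\epsilon\in[0,1]$ of $\Omega$. Assume that $\|f\|_2^2\ge|\Omega|$, and that $\|f(\cdot+z)-f\|_2^2\le\Lambda|z|$ for all $z$. Then for $|t|\ge\Lambda$,
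$$\int_{|x|\le C|t|}|u(t,x)|^p\,dx\ge\frac1{|t|}\Big(|\Omega|-C\epsilon-C(\Lambda/|t|)^{1/3}\Big).$$
\end{lemma}
\begin{proof}
Let $S_\lambda=e^{-i\lambda\Delta/2}$. The formula for the Schr\"odinger kernel gives
$$|u(t,x)|=|t|^{-d/2}|S_{1/t}f(x/t)| .$$
Let $r=(\Lambda/|t|)^{1/3}$, and let $\Omega'$ be the $(\epsilon+r)$-neighborhood of $\Omega$. Choose an $r^{-1}$-Lipschitz function $0\le\phi\le1$ that vanishes on the support of $f$ and equals $1$ off $\Omega'$.

Let $f'$ be a mollification of $f$ at scale $1/|t|$. By hypothesis,
$$\|f-f'\|_2^2\lesssim\Lambda/|t|,\qquad\|\nabla f'\|_2^2\lesssim\Lambda|t| .$$
The conservation law for mass gives
$$\Big|\frac d{d\lambda}\|\phi S_\lambda f'\|_2^2\Big|\le2r^{-1}\|\phi S_\lambda f'\|_2\|\nabla f'\|_2 .$$
Therefore
$$\|\phi S_{1/t}f\|_2\le2\|f-f'\|_2+(r|t|)^{-1}\|\nabla f'\|_2\lesssim r^{1/2}.$$
So $\int_{\Omega'}|S_{1/t}f|^2\ge|\Omega|-Cr$, while $|\Omega'|\le|\Omega|+C(\epsilon+r)$. By H\"older's inequality,
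$$|t|\int_{t\Omega'}|u|^p\,dx=\int_{\Omega'}|S_{1/t}f|^p\ge|\Omega'|^{-\frac1d}\Big(\int_{\Omega'}|S_{1/t}f|^2\Big)^{1+\frac1d}.$$
The right side is at least $|\Omega|-C(\epsilon+r)$.
\end{proof}

Apply the lemma to $f=1_\Omega$, with $\epsilon=0$ and $\Lambda=O(1)$. Integrate over $\Lambda\le|t|\le R/C$ and use \eqref{change}. We get
$$\int_{B_R}|E1_\Omega|^p\ge|\Omega|\log R-O(1).$$
It remains to prove the matching upper bound for all $|f|\le1_\Omega$.

\medskip

By duality, it suffices to show that
\begin{equation}\label{dual}
\int_\Omega|F|\le(|\Omega|\log R+C)^{1/p}+\frac CR,
\end{equation}
where
$$F(\xi)=\int_{B_R}G(x)\,e(-x'\cdot\xi-x_n|\xi|^2)\,dx$$
and $G$ is any function with $\|G\|_{p'}=1$.

The function $F$ is entire, and it is bounded by $e^{CR}$ on the polydisc of radius $4$. So a Taylor polynomial $P$ of degree $O(R)$ approximates it within $e^{-R}$ on the polydisc of radius $3$. On $[-2,2]^d$, the derivatives of $P$ of order $j$ are $O_j(R^{n+j})$.

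Choose a smooth $0\le\zeta\le1$ that equals $1$ on $\Omega$ and is supported within distance $1/R$ of $\Omega$. We may take its derivatives of order $j$ to be $O_j(R^j)$. Then $\int|\nabla\zeta|\lesssim1$. Define
$$f=(f_1,f_2)=\zeta\,\frac{(P,\,R^{-1})}{(|P|^2+R^{-2})^{1/2}} .$$
The first component nearly attains the left side of \eqref{dual}:
\begin{equation}\label{pair}
\|Ef_1\|_{L^p(B_R)}\ge\operatorname{Re}\int f_1\bar F\ge\int_\Omega|F|-\frac CR .
\end{equation}
The second component ensures that $|f|=\zeta$. In particular,
$$|\Omega|\le m\le|\Omega|+C/R .$$
The derivatives of $f$ of order at most $3d+2$ are bounded by $B=R^{C_1}$, for some $C_1\ge1$.

We next bound the variation of $f$. Let $\psi$ be one of the three real components of $(P,R^{-1})(|P|^2+R^{-2})^{-1/2}$, restricted to a line parallel to a coordinate axis. Squaring the equation $\psi=\lambda$ and clearing the denominator gives a polynomial equation of degree $O(R)$. This equation is trivial for at most two values of $\lambda$. So $\psi$ takes almost every value in $[-1,1]$ at most $O(R)$ times, and its total variation is $O(R)$. By Fubini's theorem, $\int|\nabla f|\lesssim R$. Since $|f|\le1$, it follows that
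$$\|f(\cdot+z)-f\|_2^2\lesssim R|z| .$$

Thus Lemma \ref{far} applies with $\epsilon=1/R$ and $\Lambda=C_2R$, where we take $C_2\ge4\pi$. Let $s=B^4$. Using $(1+t^2/s^2)^{-1/2}\ge1-t^2/s^2$ and $\log s\lesssim\log R$, we find that
$$\int_{\Lambda\le|t|\le s}\frac{N(t)\,dt}{(1+t^2/s^2)^{1/2}}\ge2|\Omega|\log\frac sR-O(1).$$
By Proposition \ref{weighted}, the same integral over all of $\R$ is at most $2|\Omega|\log s+O(1)$. Subtract the first bound from the second. On $|t|\le\Lambda$ the weight is $1-O(R^{-6})$, so
$$\int_{|t|\le\Lambda}N(t)\,dt\le2|\Omega|\log R+O(1).$$
Now $N(t)$ dominates the contribution of $f_1$ alone, and $B_R$ lies in the slab $|t|\le\Lambda$. By \eqref{change},
$$\int_{B_R}|Ef_1|^p\le|\Omega|\log R+O(1).$$
Together with \eqref{pair}, this gives \eqref{dual} and completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{A} S. Alesker, {\em Solvability of the quaternionic Monge--Amp\`ere equation on compact manifolds with a flat hyperK\"ahler metric}, Adv. Math. 241 (2013), 192--219.

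\bibitem{BCC} T. Borges, T. Chan, M. Chen, D. Liu, Y. Xi and Y. Zhan, {\em Restriction and Kakeya maximal estimates in $\R^4$}, arXiv:2511.22824.

\bibitem{C} P.-h. Chung, {\em The sharp Fourier extension estimate for the sphere}, arXiv:2611.11060.

\bibitem{D} C. Demeter, {\em On the restriction theorem for paraboloid in $\R^4$}, arXiv:1701.03523.

\bibitem{G} L. Guth, {\em Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018), 81--142.

\bibitem{M} T. Moreira, {\em Refinements on the Restriction and Kakeya problems range in $\R^4$}, arXiv:2610.06181.

\bibitem{OA} OpenAI, manuscript on the Euclidean local smoothing conjecture in all dimensions, October 2026. The restriction estimates are its Lemma 9.2 and Corollary 9.3, as quoted in \cite{C}.

\bibitem{R} {\em Local smoothing for wave equations with rough coefficients}, preprint, arXiv:2612.42675.

\bibitem{S} D. Serre, {\em Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

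\bibitem{T} F. Temur, {\em The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.

\bibitem{WW} H. Wang and S. Wu, {\em Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

\end{thebibliography}

\end{document}
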